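\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{palatino}
\usepackage{enumitem}
\usepackage[colorlinks, urlcolor=blue, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dfn}[1]{{\em #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Round handles and non-Weinstein Liouville domains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{57R17, 57K33, 57K43}

\begin{abstract}
We show that there is a simply connected $4$-dimensional Liouville domain that is smoothly built from handles of index at most $2$, but is not Liouville homotopic to a Weinstein domain. This answers, in dimension four, the question of whether the handle structure is the only obstruction to deforming a Liouville domain to a Weinstein domain. As a consequence, we obtain examples with any finitely presented fundamental group. The construction uses symplectic round $1$-handles and Luttinger surgery to remove the third cohomology of a Liouville domain with disconnected boundary. The obstruction comes from rigid holomorphic planes, which retain the cocores of certain Weinstein $2$-handles throughout any Liouville homotopy.
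\end{abstract}

\maketitle

\section{Introduction}

A long-standing problem in symplectic topology is to understand the difference between Liouville and Weinstein domains. Recall that a \dfn{Liouville domain} is a compact manifold $X$ with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the vector field $V$ defined by $\iota_Vd\lambda=\lambda$ points transversely out of $\partial X$. It is a \dfn{Weinstein domain} if $V$ is gradient-like for a Morse function that is constant on $\partial X$. A \dfn{Liouville homotopy} is a smooth path of $1$-forms, each of which makes $X$ a Liouville domain. Up to Liouville homotopy, Weinstein domains are the same as Stein domains \cite{CE}.

A Weinstein domain of dimension $2n$ is built from handles of index at most $n$. A Liouville domain need not be. McDuff \cite{McDuff91} found $4$-dimensional Liouville domains with disconnected boundary, and further examples were given by Geiges \cite{Geiges} and Mitsumatsu \cite{Mitsumatsu}. Bowden \cite{Bowden} later used such domains to produce contact $3$-manifolds that have Liouville fillings but no Stein fillings. All of these domains have nonzero third homology, and to our knowledge every Liouville domain known not to be Weinstein lacks the required smooth handle decomposition. This leaves the following well-known question. We refer to \cite{BC, Eliashberg18, EOY} for discussions of it.

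\begin{question}\label{q:main}
Suppose that a Liouville domain of dimension $2n$ has a smooth handle decomposition with handles of index at most $n$. Is it Liouville homotopic to a Weinstein domain?
\end{question}

There are positive results after stabilization. Eliashberg, Ogawa, and Yoshiyasu \cite{EOY} proved that the product of a Liouville manifold with $\C$ is symplectomorphic to a flexible Weinstein manifold whenever this product has the homotopy type of a half-dimensional complex. Breen and Christian \cite{BC} proved that Mitsumatsu's torus bundle domains become Liouville homotopic to Weinstein domains after one stabilization.

Here we show that the answer to Question~\ref{q:main} is no in dimension four. By a \dfn{$2$-handlebody} we mean a compact smooth $4$-manifold that has a handle decomposition with handles of index at most $2$.

\begin{theorem}\label{thm:main}
There is a $4$-dimensional Liouville domain $(X,\lambda)$ such that $X$ is a simply connected $2$-handlebody, but $(X,\lambda)$ is not Liouville homotopic to a Weinstein domain.
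\end{theorem}

The obstruction survives boundary connected sums, and so there are many such domains.

\begin{corollary}\label{cor:sums}
For any $4$-dimensional Weinstein domain $X'$, the boundary connected sum $X\natural X'$ is a $2$-handlebody that is not Liouville homotopic to a Weinstein domain. In particular, every finitely presented group is the fundamental group of infinitely many homotopy inequivalent counterexamples to Question~\ref{q:main}.
\end{corollary}

\begin{remark}
The primitives of a fixed symplectic form that make $X$ a Liouville domain form a convex set. Thus no primitive of $d\lambda$ makes $X$ a Weinstein domain.
\end{remark}

\subsection{Round $1$-handles}
The starting point for our construction is an idea of Etnyre, Ozbagci, and Tosun \cite{EOT}. They build Stein rational homology cobordisms from lens spaces to Seifert fibered spaces with complementary legs, by attaching a symplectic round $1$-handle to a knot in the lens space and a torus knot in $\partial(S^1\times D^3)$. The handle changes the boundary by a normal sum. It changes the fundamental group by adjoining a root of the knot, and so its effect on homology is only torsion.

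We would like to use a handle of this kind to turn the third cohomology of a Liouville domain with two boundary components into torsion. A Stein cobordism never changes the third homology, so the construction has to be modified. We join the two boundary components by a round $1$-handle and adjoin a $k$th root of the {\em meridian} of the attaching knot, by performing Luttinger surgery on a Lagrangian torus that runs through the handle. This changes the third cohomology from $\Z$ to $\Z/k\Z$. Two such handles of relatively prime orders remove it altogether, and we obtain the following result.

\begin{theorem}\label{thm:W}
There is a $4$-dimensional Liouville domain $W$ with connected boundary such that the image of $\pi_1(\partial W)$ is a proper subgroup of $\pi_1(W)$ whose normal closure is all of $\pi_1(W)$.
\end{theorem}

Since the subgroup is proper, $W$ is not a $2$-handlebody. Since it normally generates, the $3$-handles of $W$ can be canceled smoothly after some $2$-handles are attached, as we will see in Section~\ref{sec:cancel}.

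\subsection{Removing $2$-handles}
We now describe a class of Weinstein $2$-handles for which this cancellation cannot produce a Weinstein domain. Let $(r,\psi)$ be polar coordinates on $\R^2$, set $\rho=r^2/2$, and let $\theta$ be the coordinate on $S^1=\R/2\pi\Z$. For $R>1$ we consider the solid torus and contact form
\begin{equation}\label{eq:model}
N_R=S^1\times\{\rho\leq R\},\qquad \alpha_0=(1-\rho)\,d\theta+\rho\,d\psi .
\end{equation}
The circle $K_0=\{\rho=1,\ \psi=0\}$ is Legendrian. We call a Legendrian link \dfn{toric} if its components are the images of $K_0$ under disjoint, coorientation preserving, contact embeddings of $(N_R,\ker\alpha_0)$, for some $R>1$. Every smooth knot has a toric representative, see Lemma~\ref{lem:toric}.

\begin{theorem}\label{thm:remove}
Let $W$ be a $4$-dimensional Liouville domain, and let $X$ be obtained from $W$ by attaching Weinstein $2$-handles along a toric Legendrian link. If $X$ is Liouville homotopic to a Weinstein domain, then $W$ is a $2$-handlebody.
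\end{theorem}

\begin{remark}
The closest earlier results that we know of are Eliashberg's theorem that fillings of connected sums arise by attaching a $1$-handle \cite{Eliashberg90, CE}, and the theorem of Christian and Menke \cite{CM} that every exact filling of Legendrian surgery on a knot that has been stabilized with both signs arises by attaching a $2$-handle to an exact filling of the original manifold. Those results decompose an arbitrary filling. In Theorem~\ref{thm:remove} the decomposition is given, and the point is to carry it along a homotopy until it can be compared with a plurisubharmonic function.
\end{remark}

The proof of Theorem~\ref{thm:remove} goes as follows. In Section~\ref{sec:handles} we perturb the cocores of the $2$-handles to symplectic disks, and find a contact form for which their boundaries are the shortest Reeb orbits. In Section~\ref{sec:planes} we complete these disks to holomorphic planes of index zero. Like exceptional spheres in a closed symplectic $4$-manifold \cite{McDuff90}, the planes persist under deformation. If the deformation ends at a Stein domain, then the maximum principle shows that their exterior, which is $W$, is a $2$-handlebody. Theorem~\ref{thm:W} is proven in Section~\ref{sec:round}, and Theorem~\ref{thm:main} and Corollary~\ref{cor:sums} are deduced in Section~\ref{sec:cancel}. We refer to \cite{CE} for background on Liouville and Weinstein domains, and to \cite{GS} for handle calculus.

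\subsection{Final remarks and questions}
Our obstruction relies on positivity of intersections, so it says nothing about Question~\ref{q:main} in dimensions greater than four. It also concerns the Liouville homotopy class of a compact domain. We do not know whether the completion of $X$ is symplectomorphic to a Weinstein manifold, or whether the smooth manifold $X$ carries an unrelated Stein structure. Finally, our examples have nonzero second homology. This suggests the following question.

\begin{question}
Is there a contractible $4$-dimensional Liouville domain that is not Liouville homotopic to a Weinstein domain?
\end{question}

\section{Round $1$-handles and Luttinger surgery}\label{sec:round}
In this section we construct the domain $W$ in Theorem~\ref{thm:W}. We first find two Lagrangian tori, and then do surgery on them.

\subsection{Lagrangian tori through round $1$-handles}
We begin with one of the examples of Geiges \cite{Geiges} and Mitsumatsu \cite{Mitsumatsu}. The matrix
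\[
A=\begin{pmatrix}3&1\\2&1\end{pmatrix}\in SL(2,\Z)
\]
has eigenvalues $e^{\pm\nu}=2\pm\sqrt3$. Choose linear coordinates $x,y$ on $\R^2$ with $x\circ A=e^{-\nu}x$ and $y\circ A=e^{\nu}y$. Let $M$ be the quotient of $(\R^2/\Z^2)\times\R$ by the map $(v,z)\mapsto(Av,z+\nu)$. The forms $e^z\,dx$ and $e^{-z}\,dy$ descend to $M$. Let $s$ be the coordinate on $I=[-1,1]$, and on $M\times I$ set
\[
\lambda=se^z\,dx+e^{-z}\,dy .
\]
Then $d\lambda\wedge d\lambda=2\,ds\wedge dx\wedge dy\wedge dz$ and the Liouville vector field is $2s\,\partial_s-\partial_z$. Thus $(M\times I,\lambda)$ is a Liouville domain.

The points $(0,0)$ and $(1/2,0)$ of $\R^2/\Z^2$ are fixed by $A$, so they determine disjoint knots $c_1,c_2\subset M$ tangent to $\partial_z$. The annuli $c_i\times I$ are tangent to the Liouville vector field and $\lambda$ restricts to zero on them. These are examples of the Lagrangian cylinders studied in \cite{CLMM}. In particular, the knots $c_i\times\{\pm1\}$ are Legendrian.

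We now recall the \dfn{symplectic round $1$-handle}, see \cite{Adachi, Avdek}. On $S^1\times\R^3$, with coordinates $(\theta,w,q,p)$, consider the form
\[
w\,d\theta-q\,dp-2p\,dq,
\]
whose Liouville vector field is $w\,\partial_w-q\,\partial_q+2p\,\partial_p$. The handle is a neighborhood $S^1\times[-1,1]\times D^2$ in $\{|q|\leq1\}$ of the core annulus $\{w=p=0,\ |q|\leq1\}$. It can be attached along standard neighborhoods of any two disjoint oriented Legendrian knots in the boundary of a Liouville domain. The Liouville forms fit together, and the two knots are identified with the two ends of the core, both oriented by $\partial_\theta$.

For $i=1,2$ we attach a round $1$-handle $H_i$ to $M\times I$ along $c_i\times\{1\}$ and $c_i\times\{-1\}$, both oriented by $\partial_z$. Call the resulting Liouville domain $W_0$, and let $T_i$ be the union of $c_i\times I$ and the core of $H_i$. Both annuli are tangent to the Liouville vector field, so they fit together smoothly. By our choice of orientations $T_i$ is a torus. The Liouville form restricts to zero on both annuli, and hence $T_1$ and $T_2$ are disjoint exact Lagrangian tori in the interior of $W_0$.

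\subsection{Surgery on the tori}
We will need the following exact version of Luttinger surgery \cite{Luttinger}. The gluing map is the one used in \cite{ADK}.

\begin{lemma}\label{lem:luttinger}
Let $T$ be a Lagrangian torus in the interior of a $4$-dimensional Liouville domain, with $\lambda|_T$ exact. Let $m$ be a meridian of $T$, let $\tau$ be the Lagrangian push-off of an essential simple closed curve on $T$, and let $k\in\Z$. If we remove a neighborhood of $T$ and glue in $T^2\times D^2$ so that the class $m+k\tau$ bounds a disk, then the result is again a Liouville domain.
\end{lemma}

\begin{proof}
Identify a neighborhood of $T$ symplectically with $U=(\R/\Z)^2\times(-2\delta,2\delta)^2\subset T^*T^2$, in coordinates $(x_1,x_2,y_1,y_2)$ for which $\tau$ is the class of the $x_1$-circle. On $U$ the difference between $\lambda$ and $y_1\,dx_1+y_2\,dx_2$ is closed and has no periods. After adding to $\lambda$ the differential of a function supported in $U$, and decreasing $\delta$, we may therefore assume that the two forms agree on $U$.

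Let $U'=(\R/\Z)^2\times[-\delta,\delta]^2$. Choose a smooth function $\chi$ such that $\chi(u)=0$ for $u\leq-\delta/2$, $\chi(u)=1$ for $u\geq\delta/2$, and $\chi'$ is even. Define $\Phi\colon U\setminus U'\to U\setminus U'$ to be the identity where $y_2\leq0$, and by
\[
\Phi(x_1,x_2,y_1,y_2)=(x_1+k\chi(y_1),x_2,y_1,y_2)
\]
where $y_2>0$. This map is smooth because $k\chi(y_1)$ is an integer when $|y_1|\geq\delta/2$. We have $\Phi^*\lambda=\lambda+df$, where $f=0$ for $y_2\leq0$ and
\[
f=k\int_{-\infty}^{y_1}u\chi'(u)\,du
\]
for $y_2>0$. Since $\chi'$ is even, $f$ vanishes when $|y_1|\geq\delta/2$, and so it is a smooth function on $U\setminus U'$.

Now remove $U'$ from the domain and glue in a copy of $U$ using $\Phi$. On this copy we use the form $\lambda+d(\beta f)$, where $\beta$ vanishes near $U'$ and equals $1$ outside a compact subset of $U$. This form extends by $\lambda$ to a primitive of the glued symplectic form, and nothing has changed near the boundary of the domain. Finally, $\Phi$ takes $m$ to $m\pm k\tau$, where the sign depends on the orientation of $m$ and can be changed by replacing $k$ with $-k$.
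\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:W}]
Choose a simple closed curve on $T_i$ that runs once along $c_i\times I$ from $s=-1$ to $s=1$ and returns through $H_i$. Let $\tau_i$ be its Lagrangian push-off and let $m_i$ be a meridian of $T_i$. Set $k_1=2$ and $k_2=3$. Let $W$ be the Liouville domain obtained from $W_0$ by applying Lemma~\ref{lem:luttinger} to the classes $m_i+k_i\tau_i$.

Let $\nu(c_i)$ be a tubular neighborhood of $c_i$ in $M$, and let $E$ be the exterior of $c_1\cup c_2$. Smoothly, we may assume that $H_i$ is attached along $\nu(c_i)\times\{\pm1\}$. Then $P_i=(\nu(c_i)\times I)\cup H_i$ is a tubular neighborhood of $T_i$, and
\[
\pi_1(\partial P_i)=\pi_1(\partial\nu(c_i))\oplus\Z\tau_i,\qquad m_i\in\pi_1(\partial\nu(c_i)).
\]
The surgery replaces $P_i$ with a copy $P_i'$ of $T^2\times D^2$ that has the same boundary, and $\pi_1(P_i')$ is the quotient of $\pi_1(\partial P_i)$ by $m_i+k_i\tau_i$. We have
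\[
W=(E\times I)\cup P_1'\cup P_2',
\]
where $P_i'$ meets $E\times I$ in the connected set $\partial\nu(c_i)\times I$. By van Kampen's theorem, the quotient of $\pi_1(W)$ by the normal closure of $\pi_1(E\times I)$ is
\[
G=\langle\tau_1,\tau_2\mid\tau_1^2,\ \tau_2^3\rangle\cong\Z/2\Z*\Z/3\Z .
\]

The boundary of $W$ consists of $E\times\{1\}$ and $E\times\{-1\}$, joined by one copy of $T^2\times[-1,1]$ from each round handle. In particular it is connected. Its fundamental group is generated by $\pi_1(E\times\{1\})$, a conjugate of $\pi_1(E\times\{-1\})$, and a loop that goes from $E\times\{1\}$ to $E\times\{-1\}$ along $H_1$ and returns along $H_2$. The first two groups map trivially to $G$, and the loop maps to $\tau_1\tau_2^{-1}$. Thus $\pi_1(\partial W)$ has cyclic image in $G$. Since $G$ is not cyclic, $\pi_1(\partial W)$ does not surject onto $\pi_1(W)$.

On the other hand, the normal closure of the image of $\pi_1(\partial W)$ contains the image of $\pi_1(E\times I)$. The quotient of $\pi_1(W)$ by this normal closure is therefore obtained from $G$ by adding the relation $\tau_1=\tau_2$, and so it is trivial.
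\end{proof}

\section{Canceling the $3$-handles}\label{sec:cancel}
In this section we deduce Theorem~\ref{thm:main} from Theorems~\ref{thm:W} and~\ref{thm:remove}. The missing ingredient is the following proposition.

\begin{proposition}\label{prop:cancel}
Let $W$ be a $4$-dimensional Liouville domain with connected boundary, and suppose that the image of $\pi_1(\partial W)$ normally generates $\pi_1(W)$. Then there is a toric Legendrian link in $\partial W$ such that attaching Weinstein $2$-handles along it gives a simply connected $2$-handlebody.
\end{proposition}

We first note that being toric places no restriction on the smooth type of a knot.

\begin{lemma}\label{lem:toric}
Any knot in a cooriented contact $3$-manifold is smoothly isotopic to a toric Legendrian knot. The corresponding copy of $N_R$ can be taken in any given neighborhood of the knot.
\end{lemma}

\begin{proof}
After a $C^0$-small isotopy the knot is transverse. It then has a neighborhood $S^1\times\{\rho\leq\delta\}$ with contact form $d\theta+\rho\,d\varphi$, where $\varphi$ is the angular coordinate on the disk. Choose an integer $n>1/\delta$ and set
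\[
\psi=\varphi+n\theta,\qquad \rho'=\frac{\rho}{1-(n-1)\rho}.
\]
These are coordinates on a neighborhood of $\{\rho\leq1/n\}=\{\rho'\leq1\}$, and
\[
d\theta+\rho\,d\varphi=\bigl(1-(n-1)\rho\bigr)\bigl((1-\rho')\,d\theta+\rho'\,d\psi\bigr).
\]
So we have found a copy of $N_R$, for some $R>1$, whose core is the transverse knot. The knot $K_0$ is smoothly isotopic to this core.
\end{proof}

We do not control the framing in Lemma~\ref{lem:toric}, so we need a way of canceling $3$-handles that works for all framings. Take a handle decomposition of $W$, ordered by index, with one $0$-handle and no $4$-handles. Let $Q$ be the boundary of the union of the handles of index at most $2$, and let $S_1,\ldots,S_r\subset Q$ be the cooriented attaching spheres of the $3$-handles. The intersections of an oriented closed curve in $Q$ with these spheres spell a cyclic word in letters $g_1^{\pm1},\ldots,g_r^{\pm1}$.

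\begin{definition}
A \dfn{dual system} for $W$ is a handle decomposition as above, together with belt circles $b_1,\ldots,b_r\subset Q$ of distinct $2$-handles, such that the cyclic word of $b_j$ freely reduces to $g_j$. Its \dfn{excess} is the total length of these $r$ words, before reduction, minus $r$.
\end{definition}

If the excess is zero, then $b_j$ meets $S_j$ once and misses the other spheres. In this case all the $3$-handles can be canceled, and $W$ is a $2$-handlebody.

\begin{lemma}\label{lem:dual}
If $\partial W$ is connected and the image of $\pi_1(\partial W)$ normally generates $\pi_1(W)$, then $W$ has a dual system.
\end{lemma}

\begin{proof}
Turn a handle decomposition upside down. Then $W$ is built from $\partial W\times[0,1]$ by attaching $r$ handles of index $1$ with belt spheres $S_j$, then $2$-handles along the original belt circles in $Q$, and then handles of higher index. We have $\pi_1(Q)=\pi_1(\partial W)*F$, where $F$ is the free group on $g_1,\ldots,g_r$, and the word of a curve represents its image in $F$. By hypothesis the words of the attaching circles normally generate $F$. So each $g_j$ is a product of conjugates of these words and their inverses.

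Add $r$ canceling pairs of $2$- and $3$-handles to the upside down decomposition. The new attaching circles have trivial words. By sliding the $j$th one over the old $2$-handles along suitable bands, we can arrange that its word represents the conjugacy class of $g_j$. Turning the decomposition over again gives a dual system.
\end{proof}

\begin{lemma}\label{lem:reduce}
Suppose that $W$ has a dual system of excess $e>0$. Then there is a knot $K\subset\partial W$ such that the result of attaching a $2$-handle along $K$, with any framing, has a dual system of excess $e-2$.
\end{lemma}

\begin{proof}
The word of some $b_j$ contains two cyclically adjacent letters that cancel. Thus there is an arc $a\subset b_j$ whose interior misses all the spheres, and whose two ends meet some $S_i$ from the same side. Join the ends of $a$ by an arc $a'\subset S_i$ whose interior misses $b_1,\ldots,b_r$. We can choose a thin embedded annulus $B\subset Q$, one of whose boundary components is $a\cup a'$, that meets the spheres only in $a'$ and the curves $b_1,\ldots,b_r$ only in $a$. Along $a'$ it leaves $S_i$ on the same side as $a$, so that it looks like a collar of the boundary of a bigon. Let $K$ be the other boundary component of $B$. It misses the spheres, so it is a knot in $\partial W$.

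We are free to add full twists to $B$ around the interior of $a$. This does not change the isotopy class of $K$ in the complement of the spheres, but each twist changes the framing that $B$ induces on $K$ by $\pm1$. So, given a framing of $K$, we may assume that it is induced by $B$.

Attach the new $2$-handle before the $3$-handles. The level $Q$ changes by surgery on $K$, and it still contains the belt circles $b_1,\ldots,b_r$ and the attaching spheres $S_1,\ldots,S_r$. In the new level, a meridional disk of the surgery torus caps off $B$. The result is an embedded bigon with boundary $a\cup a'$ whose interior misses these circles and spheres. Pushing $a$ across the bigon, or equivalently moving the attaching spheres by the inverse isotopy, deletes the two canceling letters and makes no other change to the words.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cancel}]
We build the link one component at a time. Suppose that $W'$ is obtained from $W$ by attaching Weinstein $2$-handles along a toric link $L$, and let $K$ be any knot in $\partial W'$. Each component of $L$ is isotopic to the core of its copy of $N_R$, so after surgery these copies are still solid tori. We may therefore isotope $K$ off of them and regard it as a knot in $\partial W$. By Lemma~\ref{lem:toric}, after a further isotopy $L\cup K$ is a toric link. In other words, by enlarging the toric link we can attach a $2$-handle to $W'$ along any prescribed smooth knot, with some framing.

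By Lemmas~\ref{lem:dual} and~\ref{lem:reduce}, after finitely many such steps we reach a manifold with a dual system of excess zero, which is a $2$-handlebody. The fundamental group of a $2$-handlebody is generated by loops in its boundary. So finitely many further steps give a simply connected $2$-handlebody.
\end{proof}

We will prove Theorem~\ref{thm:remove} in the next two sections. Assuming it, we can establish our main results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $W$ be the domain in Theorem~\ref{thm:W}, and let $X$ be the simply connected $2$-handlebody obtained from it by Proposition~\ref{prop:cancel}. Then $X$ is a Liouville domain. If it were Liouville homotopic to a Weinstein domain, then $W$ would be a $2$-handlebody by Theorem~\ref{thm:remove}. Turning the handles upside down, we would see that $\pi_1(\partial W)$ surjects onto $\pi_1(W)$. This contradicts Theorem~\ref{thm:W}.
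\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sums}]
Clearly $X\natural X'$ is a $2$-handlebody. We may attach the Weinstein $1$-handle away from the solid tori of the toric link. Then $X\natural X'$ is obtained from $W\natural X'$ by attaching $2$-handles along a toric link. Under the projection $\pi_1(W)*\pi_1(X')\to\pi_1(W)$, the group $\pi_1(\partial W\#\partial X')$ has the same image as $\pi_1(\partial W)$. So $W\natural X'$ is not a $2$-handlebody, and the first claim follows from Theorem~\ref{thm:remove}.

For the second claim, we realize a finite presentation by attaching Weinstein $1$- and $2$-handles to $B^4$. Boundary connected sums with copies of the disk cotangent bundle of $S^2$ then make the second Betti number arbitrarily large.
\end{proof}

\section{Handles attached along toric links}\label{sec:handles}
For the rest of the paper, $(X,\lambda)$ is obtained from a Liouville domain $W$ by attaching Weinstein $2$-handles along a toric link with $l$ components, and $(Y,\xi)$ is its contact boundary. The goal of this section is the following proposition. If $D\subset X$ is a disk with boundary in $Y$ and $\sigma$ is a trivialization of $\xi|_{\partial D}$, then $\sigma$ together with the Liouville and Reeb vector fields trivializes $TX|_{\partial D}$. We write $c_1^\sigma(D)$ for the corresponding relative first Chern number of $TX|_D$.

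\begin{proposition}\label{prop:disks}
There are disjoint, properly embedded, symplectic disks $D_1,\ldots,D_l\subset X$ and a nondegenerate contact form $\alpha$ for $\xi$ with the following properties.
\begin{enumerate}
\item The disks are tangent to the Liouville vector field near $Y$, and their exterior is diffeomorphic to $W$.
\item The knots $\gamma_i=\partial D_i$ are simple Reeb orbits of $\alpha$, all of the same period. Every other closed Reeb orbit has strictly larger period.
\item There is a trivialization $\sigma$ of $\xi|_{\gamma_i}$ for which $c_1^\sigma(D_i)=0$ and the Conley--Zehnder index $\mu^\sigma(\gamma_i)$ is $1$.
\end{enumerate}
\end{proposition}

The construction takes place near each handle separately, so we consider one component $K_0\subset N_R\subset\partial W$. The vector field $Z=\partial_\theta$ generates a circle action on $N_R$ that preserves $\alpha_0$, and $K_0$ is one of its orbits. We begin by attaching the handle of \cite{Weinstein} equivariantly. This is no loss of generality, as the choices made in attaching a Weinstein handle do not affect the Liouville homotopy class of the result.

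Near $K_0$ we have $\alpha_0/\rho=d\psi+p\,d\theta$, where $p=(1-\rho)/\rho$. After moving $\partial W$ in the completion of $W$, we can assume that the Liouville form restricts to a $Z$-invariant form on $N_R$ that equals $d\psi+p\,d\theta$ near $K_0$. Write the points of $\R^4$ as pairs $(x,y)$ with $x,y\in\R^2=\C$, and use a dot for the real inner product. The handle is modeled on
\[
\lambda=-x\cdot dy-2y\cdot dx,\qquad V=-x\cdot\partial_x+2y\cdot\partial_y .
\]
The map
\[
(\theta,\psi,p)\mapsto\bigl(e^{i\theta},-(\psi+ip)e^{i\theta}\bigr)
\]
into the hypersurface $\{|x|=1\}$ pulls $\lambda$ back to $d\psi+p\,d\theta$. It takes $Z$ to the generator of the action $(x,y)\mapsto(e^{i\theta}x,e^{i\theta}y)$, which preserves $\lambda$, and we denote this generator by $Z$ as well. We use this map to attach a handle in $\{|x|\leq1\}$ whose shape depends only on $|x|$ and $|y|$, and which is given by $|y|\leq\delta$ when $|x|$ is small. Its cocore is $\{x=0,\ |y|\leq\delta\}$, and we denote the boundary of the cocore by $\Lambda$.

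Let $N'\subset Y$ be the result of the surgery on $N_R$. Then $Z$ generates a free circle action on $N'$ that preserves $\lambda|_{N'}$. We set $h=\lambda(Z)$. On the handle $h=-y\cdot(ix)$, and on $N_R$ the function $h$ is a positive multiple of $1-\rho$.

\begin{lemma}\label{lem:disk}
The cocore is properly isotopic to a symplectic disk $D$ that is tangent to $V$ near its boundary. The oriented boundary $\gamma$ of $D$ is an orbit of $Z$ on which $h>0$. If $\sigma$ is a $Z$-invariant trivialization of $\xi|_\gamma$, then $c_1^\sigma(D)=0$.
\end{lemma}

\begin{proof}
Choose a small positive function $c(r)$ on $[0,\delta]$ that is constant near $0$, is a constant multiple of $r^{-3/2}$ near $\delta$, and satisfies $(r^2c)'>0$ for $r>0$. Let
\[
D=\{(x,y)\mid x=c(|y|)\,iy,\ |y|\leq\delta\}.
\]
Scaling $c$ to zero gives an isotopy to the cocore. Writing $y=re^{i\theta}$, we compute that $\lambda|_D=r^2c(r)\,d\theta$. So $D$ is symplectic, and its oriented boundary is an orbit of $Z$ on which $h=\delta^2c(\delta)>0$. Near the boundary $|x|^2|y|$ is constant on $D$, and it follows that $D$ is tangent to $V$ there.

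We have $d\lambda=dx_1\wedge dy_1+dx_2\wedge dy_2$. With respect to the compatible complex structure taking $\partial_{x_j}$ to $\partial_{y_j}$, the circle acts through $SO(2)\subset SU(2)$. A constant section of the determinant line bundle of $T\R^4$ is therefore $Z$-invariant. Any two invariant symplectic trivializations of $TX|_\gamma$ are homotopic, since each is determined by its value at one point. Thus the trivialization of the determinant line given by $\sigma$ extends over $D$.
\end{proof}

The next lemma is where we use that the link is toric. Its proof is a special case of Lutz's classification of invariant contact structures on circle bundles \cite{Lutz}.

\begin{lemma}\label{lem:thick}
For some $R'>1$ there is an equivariant, coorientation preserving, contact embedding of $(N_{R'},\ker\alpha_0)$ into $N'$ that takes the core to $\gamma$.
\end{lemma}

\begin{proof}
Let $\beta=\lambda|_{N'}$. Since $\iota_Zd\beta=-dh$ and $\beta$ is a contact form, $0$ is a regular value of $h$ on $N'$. The flow of $V$ gives an equivariant diffeomorphism from $N_R\setminus K_0$ to $N'\setminus\Lambda$ that preserves the sign of $h$, and $h$ vanishes on $K_0$ and on $\Lambda$. So the quotient of $\{h\geq0\}\subset N'$ by the circle is a compact surface whose interior is an open disk. Hence it is a closed disk.

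We can therefore identify a neighborhood of $\{h\geq0\}$ equivariantly with a neighborhood of $S^1\times\{\rho\leq1\}$ in $S^1\times\R^2$, so that $\{h\geq0\}$ corresponds to $\{\rho\leq1\}$ and $\gamma$ corresponds to the core. Reflecting $\R^2$ if necessary, we may assume that $\beta$ and $\alpha_0$ induce the same orientation. After multiplying $\beta$ by the positive invariant function $(1-\rho)/h$, we have
\[
\beta=(1-\rho)\,d\theta+\kappa
\]
for a $1$-form $\kappa$ on the disk. By adding a function on the disk to the coordinate $\theta$, we can also arrange that $\kappa$ vanishes at the origin.

Set $\beta_t=(1-t)\alpha_0+t\beta=(1-\rho)\,d\theta+\kappa_t$. Then
\[
\beta_t\wedge d\beta_t=d\theta\wedge\bigl((1-\rho)\,d\kappa_t-\kappa_t\wedge d\rho\bigr)
\]
is affine in $t$, so $\beta_t$ is a contact form for all $t\in[0,1]$. As in the proof of Gray's theorem, define $v_t\in\ker\beta_t$ and functions $f_t$ by
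\[
\dot\beta_t+\iota_{v_t}d\beta_t=f_t\beta_t .
\]
The vector field $v_t$ is $Z$-invariant, and it vanishes along the core because $\dot\beta_t$ does. Evaluating the equation on $Z$ gives $-d\rho(v_t)=f_t(1-\rho)$, so $v_t$ is tangent to the torus $\{\rho=1\}$. Its flow is thus defined up to time $1$ on $\{\rho\leq1\}$, and hence on $N_{R'}$ for some $R'>1$. The time $1$ map is the desired embedding.
\end{proof}

We now use these large neighborhoods to make the knots $\gamma_i$ into short Reeb orbits. Similar forms are used near the binding of an open book in \cite{WendlOB}.

\begin{proof}[Proof of Proposition~\ref{prop:disks}]
Let $D_i$ be the disks from Lemma~\ref{lem:disk}. The exterior of the cocores is $W$, so Item~(1) holds. By Lemma~\ref{lem:thick} the $\gamma_i$ are the cores of disjoint copies of $N_{R'}$ in $Y$, for some $R'>1$. Let $\sigma$ be the trivialization of $\xi|_{\gamma_i}$ given by the product structure on $N_{R'}$. It is $Z$-invariant, so $c_1^\sigma(D_i)=0$.

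Fix a contact form $\alpha'$ for $\xi$ that equals $\alpha_0$ on these solid tori. Choose $0<\epsilon<1/2$ so that every closed Reeb orbit of $\alpha'$ has period at least $4\pi\epsilon$, and choose an irrational number $0<\eta<1-1/R'$. The graphs of the linear functions $\epsilon-\eta g$ and $1-g$ cross at $g=(1-\epsilon)/(1-\eta)$, which lies in $(0,R')$. So there is a smooth concave function $F$ on $[0,R']$ with
\[
F(g)=\epsilon-\eta g\ \text{ near } 0,\qquad F(g)=1-g\ \text{ near } R'.
\]
We have $\eta\leq-F'\leq1$, and both $F+g$ and $F-gF'$ are nondecreasing functions going from $\epsilon$ to $1$. It follows that $\rho=g/(F+g)$ defines a diffeomorphism of $[0,R']$, since its derivative is $(F-gF')/(F+g)^2$. We regard $g$ as a function of $\rho$ and set
\[
\alpha=(F+g)\,\alpha_0=F(g)\,d\theta+g\,d\psi
\]
on each solid torus, and $\alpha=\alpha'$ elsewhere.

On the solid tori the Reeb vector field of $\alpha$ is
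\[
\frac{\partial_\theta-F'(g)\,\partial_\psi}{F(g)-gF'(g)} .
\]
So $\gamma_i$ is an orbit of period $2\pi\epsilon$, and the linearized flow along it rotates by the angle $2\pi\eta$ with respect to $\sigma$. Thus $\gamma_i$ and its iterates are nondegenerate, and $\mu^\sigma(\gamma_i)=2\lfloor\eta\rfloor+1=1$.

A closed orbit in $N_{R'}$ that misses the core lies on a torus where $-F'$ is a rational number in $(0,1]$. If this number has denominator $b$ in lowest terms, then the period is at least $2\pi b(F-gF')$. When $b\geq2$ this is at least $4\pi\epsilon$. When $b=1$ we have $F'=-1$, so $F=1-g$ by concavity, and the period is at least $2\pi$. The orbits outside the solid tori are orbits of $\alpha'$. Hence all closed orbits other than the $\gamma_i$ have period at least $4\pi\epsilon$.

Finally, since $\eta$ is irrational, $\gamma_i$ has an invariant neighborhood that contains no other simple closed orbit. A generic small perturbation of $\alpha$ supported outside these neighborhoods is nondegenerate. By the Arzel\`a--Ascoli theorem, if it is small enough, then it creates no new orbit of period at most $3\pi\epsilon$.
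\end{proof}

\section{Holomorphic planes and Liouville homotopies}\label{sec:planes}
In this section we prove Theorem~\ref{thm:remove}. Let $\lambda_t$, for $t\in[0,1]$, be a Liouville homotopy on $X$ with $\lambda_0=\lambda$, and let $D_i$, $\gamma_i$, $\sigma$, and $\alpha$ be as in Proposition~\ref{prop:disks}. Using Gray's theorem and the Liouville flows, we identify the completions of the domains $(X,\lambda_t)$ with a single manifold $\widehat X$, smoothly in $t$, so that
\[
\lambda_t=e^s\alpha\quad\text{on an end }[s_0,\infty)\times Y
\]
for all $t$. For $s>s_0$ we let $X^s$ be the compact region bounded by $\{s\}\times Y$. The Liouville flow of $\lambda_0$ extends $D_i$ to a properly embedded symplectic plane $\widehat D_i$, which agrees with $[s_0,\infty)\times\gamma_i$ on the end.

Fix a translation invariant almost complex structure $J$ on $\R\times Y$ that takes $\partial_s$ to the Reeb vector field of $\alpha$ and restricts to a $d\alpha$-compatible complex structure on $\xi$. We call an almost complex structure on $\widehat X$ \dfn{$t$-admissible} if it is compatible with $d\lambda_t$ and equals $J$ outside a compact set. In families, the compact set is taken to be independent of the parameter.

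We recall the facts about holomorphic curves that we need. A finite energy plane $u$ that is positively asymptotic to $\gamma_i$ has Fredholm index
\begin{equation}\label{eq:index}
\operatorname{ind}(u)=-1+2c_1^\sigma(u)+\mu^\sigma(\gamma_i)=2c_1^\sigma(u).
\end{equation}
\begin{enumerate}[label=(\roman*)]
\item\label{f:auto} (Wendl \cite[Theorem~1]{WendlAT}.) In dimension four, an immersed finite energy curve of genus $g$ with nondegenerate asymptotic orbits, $n_0$ of which have even Conley--Zehnder index, is Fredholm regular if its index is greater than $2g-2+n_0$.
\item\label{f:hwz} (Hofer, Wysocki, and Zehnder \cite{HWZ}.) If a finite energy plane in $(\R\times Y,J)$ has a nondegenerate asymptotic orbit, then this orbit has Conley--Zehnder index at least $2$ in a trivialization of $\xi$ that extends over the plane. Equivalently, the plane has index at least $1$.
\item\label{f:sft} (Bourgeois, Eliashberg, Hofer, Wysocki, and Zehnder \cite{BEHWZ}.) A sequence of finite energy planes in $\widehat X$ with a fixed asymptotic orbit, holomorphic for a convergent sequence of admissible structures, has a subsequence converging to a stable, connected, holomorphic building of arithmetic genus zero. The building has a possibly empty main level in $\widehat X$ and finitely many upper levels in $\R\times Y$. The energy bound needed here follows from Stokes' theorem.
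\item\label{f:pos} (McDuff \cite{McDuffLocal}, Micallef and White \cite{MW}.) In dimension four, an isolated intersection of two holomorphic curves persists under small perturbations of the curves. Moreover, if a simple curve has a critical point, then no nearby curve that is holomorphic for a nearby almost complex structure is embedded near that point.
\end{enumerate}

\begin{proposition}\label{prop:planes}
Let $J_1$ be any $1$-admissible almost complex structure. Then there is a properly embedded $J_1$-holomorphic curve $C\subset\widehat X$ such that, for all large $s$, the curve $C$ is transverse to $\partial X^s$ and the exterior of $C\cap X^s$ in $X^s$ is diffeomorphic to $W$.
\end{proposition}

\begin{proof}
The planes $\widehat D_i$ are symplectic, and they are $J$-holomorphic on the end. So there is a $0$-admissible $J_0$ for which they are finite energy holomorphic planes. They have index $0$ by Equation~\eqref{eq:index} and Proposition~\ref{prop:disks}. Join $J_0$ to $J_1$ by a smooth path of $t$-admissible structures $J_t$. We claim that the $\widehat D_i$ extend to smooth families $u_{i,t}$, for $t\in[0,1]$, of pairwise disjoint embedded $J_t$-holomorphic planes of index $0$, with $u_{i,t}$ asymptotic to $\gamma_i$.

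Suppose we have such planes at some time $t$. They are Fredholm regular by~\ref{f:auto}. By the implicit function theorem, near each of them the parametric moduli space is an arc that projects diffeomorphically onto a neighborhood of $t$ in $[0,1]$. Outside a fixed compact subset of the domain, the nearby planes are $C^1$-close to the trivial half cylinders over the $\gamma_i$. Since the $\gamma_i$ are simple and distinct, these ends are embedded, disjoint, and transverse to the hypersurfaces $\{s\}\times Y$. On the remaining compact part, being embedded and disjoint is an open condition. So the families extend uniquely to nearby times.

Now suppose that the families are defined on $[0,t_*)$. By~\ref{f:sft}, there is a sequence $t_n\to t_*$ along which each $u_{i,t_n}$ converges to a building. Since the symplectic forms are exact, each nonconstant component of the building has a positive puncture. Every such component is thus joined, through the levels above it, to the single positive puncture at the top. As the building has genus zero and is stable, it follows that there are no nodes and no constant components.

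Assume that the building has an upper level. The top level is then a single curve $v$ in $\R\times Y$ with one positive puncture, at $\gamma_i$. By Stokes' theorem, the periods of its negative asymptotic orbits add up to at most the period of $\gamma_i$, which is the smallest period of any orbit. So if $v$ has a negative puncture, then it has exactly one and $\int v^*d\alpha=0$. This makes $v$ a trivial cylinder, which contradicts stability. If $v$ has no negative puncture, then it is a plane and it is the entire building. The relative Chern number is preserved in the limit, so $v$ has index $0$, and this contradicts~\ref{f:hwz}.

Thus each limit is a single $J_{t_*}$-holomorphic plane of index $0$ in $\widehat X$. These planes are simple because the $\gamma_i$ are, and they have distinct images because the $\gamma_i$ are distinct. They are limits of disjoint embedded curves, so they are disjoint and embedded by~\ref{f:pos}. We can now apply the second paragraph at time $t_*$. The resulting arcs contain $u_{i,t_n}$ for large $n$, and so by uniqueness they continue our families to a neighborhood of $t_*$ in $[0,1]$. This proves the claim.

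Let $C_t$ be the union of the images of $u_{1,t},\ldots,u_{l,t}$. Since $[0,1]$ is compact, for all large $s$ every $C_t$ is transverse to $\partial X^s$. Then $C_t\cap X^s$ is an isotopy of properly embedded surfaces in $X^s$, and so their exteriors are all diffeomorphic. For $t=0$ the exterior is $W$ by Proposition~\ref{prop:disks}. We take $C=C_1$.
\end{proof}

We next choose $J_1$ using the Weinstein hypothesis. Recall that a function $\phi$ on an almost complex manifold $(X,J)$ is \dfn{strictly plurisubharmonic} if $-d(d\phi\circ J)(v,Jv)>0$ for all nonzero tangent vectors $v$. We say that a Liouville domain $(X,\lambda)$ is \dfn{Stein} if $\lambda=-d\phi\circ J$ for a complex structure $J$ and a strictly plurisubharmonic function $\phi$ that has $\partial X$ as its regular maximal level set.

\begin{lemma}\label{lem:psh}
If $(X,\lambda_1)$ is Stein, then there is a $1$-admissible almost complex structure $J_1$ and a strictly plurisubharmonic function $\phi$ on $(\widehat X,J_1)$ that equals $e^s$ outside a compact set.
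\end{lemma}

\begin{proof}
Regard $(X,\lambda_1)$ as a subdomain of its completion, and let $V$ be the Liouville vector field. We start with the given complex structure $J_1$ and function $\phi$ on $X$. Since $d\phi(V)>0$ along $\partial X$, we can extend $\phi$ to $\widehat X$ so that $d\phi(V)>0$ outside $X$ and $\phi=e^s$ for large $s$. Define $U$ by $\iota_Ud\lambda_1=-d\phi$. For an almost complex structure $J_1$ compatible with $d\lambda_1$, the equation $\lambda_1=-d\phi\circ J_1$ is equivalent to $J_1V=U$.

Outside the interior of $X$ we have $d\lambda_1(V,U)=d\phi(V)>0$, so $V$ and $U$ span a symplectic plane field. We extend $J_1$ by setting $J_1V=U$ on this plane field, and by choosing any compatible extension on its symplectic complement. For large $s$ we have $V=\partial_s$, the vector field $U$ is the Reeb vector field of $\alpha$, and the complement is $\xi$. So we can take $J_1=J$ there. Now $-d(d\phi\circ J_1)=d\lambda_1$ on all of $\widehat X$, and hence $\phi$ is strictly plurisubharmonic.
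\end{proof}

The last ingredient is the familiar argument showing that holomorphic curves in the $4$-ball are ribbon surfaces, {\em cf.}\ \cite{BO}.

\begin{lemma}\label{lem:ribbon}
Let $(X',J')$ be a compact almost complex $4$-manifold, and let $\phi$ be a strictly plurisubharmonic function that has $\partial X'$ as its regular maximal level set. If $C\subset X'$ is a properly embedded $J'$-holomorphic curve that is transverse to $\partial X'$, then the exterior of $C$ is a $2$-handlebody.
\end{lemma}

\begin{proof}
Being strictly plurisubharmonic is a $C^2$-open condition. So after a perturbation in the interior of $X'$, we may assume that $\phi$ and $\phi|_C$ are Morse, that no critical point of $\phi$ lies on $C$, and that all the critical values are distinct.

At a critical point of $\phi$ we have
\[
-d(d\phi\circ J')(v,J'v)=\operatorname{Hess}\phi(v,v)+\operatorname{Hess}\phi(J'v,J'v).
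\]
Thus a subspace on which the Hessian is negative definite contains no complex line, and so the index is at most $2$. The same formula on $C$ shows that the critical points of $\phi|_C$ have index at most $1$.

We now build the exterior of $C$ using the sublevel sets of $\phi$. A critical point of $\phi$ of index $k$ contributes a $k$-handle. A critical point of $\phi|_C$ of index $k$ contributes a $(k+1)$-handle, see \cite[Proposition~6.2.1]{GS}. All of these handles have index at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:remove}]
Every Weinstein domain is Liouville homotopic to a Stein domain by \cite[Theorem~13.5]{CE}. So by hypothesis there is a Liouville homotopy $\lambda_t$ on $X$ such that $\lambda_0=\lambda$ and $(X,\lambda_1)$ is Stein. Let $J_1$ and $\phi$ be given by Lemma~\ref{lem:psh}, and let $C$ be the $J_1$-holomorphic curve given by Proposition~\ref{prop:planes}. For large $s$ we have $X^s=\{\phi\leq e^s\}$. The exterior of $C\cap X^s$ in $X^s$ is diffeomorphic to $W$, and it is a $2$-handlebody by Lemma~\ref{lem:ribbon}.
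\end{proof}

\end{document}
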